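\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand\bbR{\mathbb R}
\newcommand\bbH{\mathbb H}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fk{\mathfrak k}
\newcommand\fq{\mathfrak q}
\newcommand\fM{\mathfrak M}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cS{\mathcal S}
\newcommand\pa{\partial}
\newcommand\db{\overline{\partial}}
\newcommand\Hess{\operatorname{Hess}}
\newcommand\Dom{\operatorname{Dom}}
\newcommand\dist{\operatorname{dist}}
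\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title[$L^2$-cohomology of linear hyperK\"ahler quotients]{$L^2$-cohomology of quiver varieties and linear hyperK\"ahler quotients at arbitrary parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the $L^2$-harmonic forms on the hyperK\"ahler quotient of a quaternionic vector space by any compact group, at any central value of the moment map. On each stratum they are concentrated in middle degree, where they are identified with the intersection cohomology of the closure of the stratum. In particular, the Vafa-Witten conjecture holds for all quiver varieties, smooth or singular, with no genericity assumption. The proof has two ingredients. One is a metric local model for the quotient, valid both at the singularities and at infinity. The other is a spectral gap in odd degrees for the Witten Laplacian of the squared norm.
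\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1994, $S$-duality led to two predictions about $L^2$-harmonic forms on non-compact hyperK\"ahler manifolds. That of Sen \cite{Sen} concerns moduli spaces of monopoles. That of Vafa and Witten \cite{VW} concerns the quiver varieties $\fM_\zeta$ of Nakajima \cite{N94}. These are hyperK\"ahler quotients of a vector space by a product of unitary groups, and they are smooth and complete when the parameter $\zeta$ is generic. Write $\cH^*$ for the space of closed and coclosed $L^2$ forms. Following the reformulation of Sen's conjecture by Segal and Selby \cite{SS}, see also \cite{Hausel}, the Vafa-Witten conjecture asserts that for generic $\zeta$,
\begin{equation}\label{VW}
\cH^*(\fM_\zeta)\cong \Im[H^*_c(\fM_\zeta)\to H^*(\fM_\zeta)].
\end{equation}

Hitchin \cite{Hitchin} proved that $\cH^*$ is concentrated in middle degree on a complete hyperK\"ahler manifold when one of the K\"ahler forms has a primitive of linear growth. Progress in middle degree has come from precise descriptions of the metric at infinity. The asymptotically conical case is covered by \cite{HHM}. The reduced Hilbert scheme of points on $\mathbb C^2$ was treated by Carron \cite{Carron} for three points and by Kottke and Rochon \cite{KR} in general. Dimakis and Rochon \cite{DR} then obtained \eqref{VW} for quiver varieties whose parameter is \emph{properly generic}, by showing that the metric is quasi-asymptotically conical (QAC). Rochon \cite{Rochon} carried out a similar program for generic toric hyperK\"ahler metrics of maximal volume growth. All these results concern smooth quotients by unitary groups or tori.

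In this paper we remove the restrictions on both the parameter and the group. Let $G$ be a compact Lie group acting linearly on a quaternionic Hermitian vector space $V$, preserving its structure. Let $\mu$ be the moment map vanishing at the origin and let $\zeta\in\bbR^3\otimes(\fg^*)^G$ be arbitrary. The quotient $\fM_\zeta=\mu^{-1}(\zeta)/G$ is a complex space. The connected components of its orbit types form a Whitney stratification by hyperK\"ahler manifolds, which are in general incomplete \cite{DS,Mayrand}. We write $IH^*$ for middle perversity intersection cohomology.

\begin{theorem}\label{main}
Let $\cS$ be any stratum of $\fM_\zeta$, of real dimension $4k$, and let $\overline{\cS}$ be its closure. Then $\cH^j(\cS)=0$ for $j\neq 2k$, and the natural maps
$$
IH^{2k}_c(\overline{\cS})\longrightarrow \cH^{2k}(\cS)\longrightarrow IH^{2k}(\overline{\cS})
$$
are isomorphisms. Moreover, $IH^j(\overline{\cS})=0$ if $j$ is odd or $j>2k$.
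\end{theorem}

Applying this to the open strata gives the following.

\begin{corollary}\label{maincor}
For every Nakajima quiver variety, and more generally for every quotient $\fM_\zeta$ as above, the union $\fM_\zeta^{\mathrm{reg}}$ of the open strata satisfies
$$
\cH^*(\fM^{\mathrm{reg}}_\zeta)\cong \Im[IH^*_c(\fM_\zeta)\to IH^*(\fM_\zeta)].
$$
In particular, \eqref{VW} holds whenever $G$ acts freely on $\mu^{-1}(\zeta)$.
\end{corollary}

Here the intersection cohomology of a reducible space is the direct sum over its components. To define the maps in Theorem~\ref{main}, we need to control $L^2$ forms near the singularities. This gives a second result, which includes the analogue for these metrics of the conjecture of Cheeger, Goresky and MacPherson \cite{CGM}.

\begin{theorem}\label{local}
On every stratum $\cS$ of $\fM_\zeta$, the operator $d+d^*$ is essentially self-adjoint. The complex of sheaves on $\overline{\cS}$ of forms $u$ with $u$ and $du$ locally $L^2$ computes intersection cohomology.
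\end{theorem}

\begin{remark}
We also check in Proposition~\ref{pg} that a generic parameter is always properly generic. This is elementary. It removes the extra hypothesis from the QAC theorem of \cite{DR}, and combined with \cite{DR} it gives a second route to \eqref{VW} for generic $\zeta$. The substance of Theorem~\ref{main} thus lies in the non-generic parameters and the arbitrary groups. Its proof uses none of the analysis of \cite{KR,DR}.
\end{remark}

\begin{remark}
The Taub-NUT metric is the quotient of $\bbH^2$ by an affine action of $\bbR$, and it carries a non-zero exact $L^2$-harmonic form \cite[\S3.1]{Hitchin}. So Theorem~\ref{main} does not extend to affine actions of non-compact groups. We make no claim about Sen's conjecture.
\end{remark}

Instead of compactifying, we use Witten's deformation \cite{Witten} of $d$ by $t\rho$, where $\rho=\frac12|x|^2$. As in the weighted Hodge theory of \cite{Bueler,AS}, the deformed complex computes a topological invariant for $t>0$. Theorem~\ref{main} follows by letting $t\to0$, once we know that the deformed Laplacian is at least $t$ in odd degrees. On a cone, such a gap comes from playing two complex structures against each other. This is a quantitative form of the vanishing theorem of Galicki and Salamon \cite{GS}, which is also central to \cite{DR}, and it is related to the unitarity bounds of superconformal quantum mechanics \cite{DoS}. For $\zeta\ne0$ there is an error term $A=\Hess\rho-g$, which in general does not decay at infinity. The key point is that $A$ is nevertheless negligible on forms of low energy (Proposition~\ref{negl}). We prove this by induction on $G$, starting from a variant of Hitchin's theorem.

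The paper is organized as follows. In \S\ref{s2} we fix notation and bound the Hessian of $\rho$. In \S\ref{s3} we construct the local models, and in \S\ref{s4} we derive the Weitzenb\"ock formulas. The singularities are analyzed in \S\ref{s5}. In \S\ref{s6} we estimate the error term and obtain the gap. The theorems above are proved in \S\ref{s7}.

\section{HyperK\"ahler quotients}\label{s2}

Let $I_1,I_2,I_3$ be the complex structures of $V$ and fix an invariant inner product on $\fg$. For $\eta,\eta'\in\fg$, the components $\mu_a^\eta(x)=\frac12\langle I_a\eta x,x\rangle$ of the moment map satisfy
\begin{equation}\label{mm}
\nabla\mu_a^\eta(x)=I_a\eta x,\qquad \langle I_a\eta x,\eta'x\rangle=\mu_a^{[\eta,\eta']}(x).
\end{equation}
We call $(G,V,\zeta)$ a \textbf{triple} and set $Z=\mu^{-1}(\zeta)$. Since $\zeta$ is invariant, \eqref{mm} shows that $\fg x$, $I_1\fg x$, $I_2\fg x$, $I_3\fg x$ are mutually orthogonal for $x\in Z$. For a quiver variety, $V$ is the space of framed representations of the doubled quiver and $G=\prod \mathrm U(v_i)$.

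Consider the invariant Lipschitz function
$$
\sigma_1=\min(1,\sigma),\qquad\text{where } \sigma(x)=\min\{|\eta x| \;:\; \eta\in\fg,\ |\eta|=1\},
$$
with $\sigma=\infty$ if $\fg=0$. The \textbf{regular part} of the triple is the hyperK\"ahler orbifold
$$
M=\{x\in Z \;:\; \sigma(x)>0\}/G.
$$
We denote its metric by $g$, its dimension by $4k$ and its closure in $Z/G$ by $X$. We work with $M$ until \S\ref{s7}, where a general stratum is reduced to this case. Forms are complex valued and smooth in the orbifold sense, and distances are measured in $V/G$. Dilation by $\lambda$ maps the level $\zeta$ to the level $\lambda^2\zeta$, so $M$ is a metric cone when $\zeta=0$.

The group $G$ may be disconnected. It has no infinite strictly decreasing chain of closed subgroups, so we can argue by induction on $G$. The first such argument bounds the solutions of a linear system that degenerates wherever the stabilizer jumps.

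\begin{lemma}\label{key}
Let a compact Lie group $K$ act orthogonally on a Euclidean space $E$, and let $\ell,\Lambda\ge1$. There is a constant $C$ with the following property. Let $T$ and $\beta$ be equivariant $C^1$ maps from the unit ball of $E$ to $\operatorname{End}(E^\ell)$ and $E^\ell$, with $\|T\|_{C^1}\le\Lambda$ and $\langle Tv,v\rangle\ge\Lambda^{-1}|v|^2$. Then for $|x|\le\frac12$ there is $\xi\in\fk^\ell$ with $|\xi|\le C\|\beta\|_{C^1}$ and
\begin{equation}\label{sys}
\langle T(x)\xi x-\beta(x),\eta x\rangle=0\qquad\forall\,\eta\in\fk^\ell.
\end{equation}
The vector $\xi x\in E^\ell$ is uniquely determined by \eqref{sys}.
\end{lemma}

\begin{proof}
Uniqueness follows from the positivity of $T$. For the bound we use induction on $K$, noting that by scaling the statement for the unit ball implies it for any ball about the origin.

Write $x=z+\tau v$ with $z\in E^K$, $v\perp E^K$, $|v|=1$ and $\tau\ge0$. If $\tau=0$, take $\xi=0$. Otherwise replace $T$ by $T(z+\tau\,\cdot)$ and $\beta$ by $(\beta(z+\tau\,\cdot)-\beta(z))/\tau$. These maps are defined on the ball of radius $\frac32$ and obey the same bounds up to a fixed factor. Since $\beta(z)$ is fixed by $K$, it is orthogonal to $\eta x$, so \eqref{sys} at $x$ is the new system at $v$.

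By compactness and equivariance, it now suffices to treat $v=m+w$, where $m\perp E^K$ is a fixed unit vector and $w$ is small and lies in $E'=(\fk m)^\perp$. The stabilizer $H$ of $m$ is a proper subgroup. Let $\fq=\fh^\perp$. For small $w$ we have $E=\fq v\oplus E'$ and $\fh v=\fh w\subset E'$. Define $\kappa_0\in\fq^\ell$, and $\kappa(s)\in\fq^\ell$ for $s\in(E')^\ell$, by
$$
T\kappa_0v-\beta\perp\fq^\ell v,\qquad T(s+\kappa(s)v)\perp\fq^\ell v.
$$
These systems are uniformly non-degenerate. Hence $\kappa$ and $\kappa_0$ are $H$-equivariant functions of $w$, with $C^1$ norms at most $C$ and $C\|\beta\|_{C^1}$. Let $\pi$ be the orthogonal projection onto $(E')^\ell$ and set
$$
T's=\pi T(s+\kappa(s)v),\qquad\beta'=\pi(\beta-T\kappa_0v).
$$
Then $\langle T's,s\rangle\ge\Lambda^{-1}|s+\kappa(s)v|^2\ge c|s|^2$. By induction, the system for $(H,E',T',\beta')$ has a solution $\xi'$ with $|\xi'|\le C\|\beta\|_{C^1}$. Then $\xi=\xi'+\kappa(\xi'w)+\kappa_0$ solves \eqref{sys}.
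\end{proof}

\begin{lemma}\label{hess}
On $M$, the function $\rho=\frac12|x|^2$ satisfies $2\rho-C\le|\nabla\rho|^2\le2\rho$ and $\Hess\rho=g+A$, where $A$ is bounded and
\begin{equation}\label{avg}
A+I_1^*A+I_2^*A+I_3^*A=0.
\end{equation}
The Hessian of $\rho$ on the manifold $Z\cap\{\sigma>0\}$ is also bounded.
\end{lemma}

\begin{proof}
The component of $x$ normal to $Z$ is $\sum_aI_a\xi_ax$, where $\xi_a\in\fg$ is determined by
\begin{equation}\label{xi}
\langle\xi_ax,\eta x\rangle=\langle -I_ax,\eta x\rangle=2\zeta_a^\eta\qquad\forall\,\eta\in\fg.
\end{equation}
The first equation is invariant under dilations of $x$. Lemma~\ref{key} with $T=1$ and $\beta(x)=-I_ax$ therefore shows that $\xi_a$ is bounded. This gives the estimate on $|\nabla\rho|^2=2\rho-2\sum_a\zeta_a^{\xi_a}$.

Freeze $\xi_a$ at $x$. The function $\rho-\sum_a\mu_a^{\xi_a}$ differs from $\rho$ by a constant on $Z$, and its gradient at $x$ is tangent to $Z$. So the Hessian of $\rho|_Z$ is $v\mapsto|v|^2-\sum_a\langle I_a\xi_av,v\rangle$. Restricting to horizontal vectors gives
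\begin{equation}\label{A}
A(v,v)=-\sum_a\langle I_a\xi_av,v\rangle.
\end{equation}
The $a$-th term is preserved by $I_a^*$ and changes sign under the other two $I_b^*$, which proves \eqref{avg}.
\end{proof}

We will localize with the following partition of unity. Given $\tau>0$, take $\chi\in C_c^\infty(V)$ supported in the ball of radius $\tau$, with $\int\chi^2=1$ and $\int|d\chi|^2\le C\tau^{-2}$. For $z\in V$, put $\chi_z(x)=(\int_G\chi(\gamma x-z)^2d\gamma)^{1/2}$. This function is invariant, Lipschitz and supported within distance $\tau$ of $Gz$, and
\begin{equation}\label{ims}
\int_V\chi_z^2\,dz=1,\qquad\int_V|d\chi_z|^2\,dz\le C\tau^{-2}.
\end{equation}

\section{Local models}\label{s3}

Mayrand \cite{Mayrand} showed that a hyperK\"ahler quotient is locally isomorphic, as a complex symplectic space, to the quotient of a slice representation. We need a metric version, which is also uniform at infinity. Fix a bounded bi-invariant distance on $G$, induced near the identity by the inner product of $\fg$.

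\begin{lemma}\label{seq}
Let $(x_i)$ be a sequence in $V$. After passing to a subsequence and moving each $x_i$ in its orbit, there is a closed subgroup $H$ such that the orthogonal projection $m_i$ of $x_i$ to $V^H$ has the following properties. The sequence $x_i-m_i$ is bounded, and there are $c_i\to\infty$ with
\begin{equation}\label{sep}
|\gamma m_i-m_i|\ge c_i\dist(\gamma,H)\qquad\forall\,\gamma\in G.
\end{equation}
\end{lemma}

\begin{proof}
Let a prime denote the component orthogonal to $V^G$. If $x_i'$ has a bounded subsequence, take $H=G$. Otherwise we may assume that $|x_i'|\to\infty$ and $x_i'/|x_i'|\to m$. The stabilizer $K$ of $m$ is a proper subgroup. By the slice theorem we can move $x_i$ so that $x_i\perp\fg m$, without changing this limit.

By induction, the lemma holds for $K$ and gives $H\subset K$, $m_i$ and $c_i$. The points $s_i=m_i'/|x_i'|$ are orthogonal to $\fg m$ and tend to $m$. If $\kappa\in K$ is nearest to $\gamma\in G$, the tubular neighborhood theorem for $Gm$ gives
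$$
|\gamma s_i-s_i|\ge c\,\big(\dist(\gamma,K)+|\kappa s_i-s_i|\big).
$$
Multiplying by $|x_i'|$ yields \eqref{sep}, with $c\min(|x_i'|,c_i)$ in place of $c_i$.
\end{proof}

\begin{proposition}\label{model}
Suppose that $\lambda_i=1$ for all $i$ or that $\lambda_i\to\infty$. Let $x_i\in\mu^{-1}(\lambda_i^2\zeta)$ and let $H$, $m_i$ be as in Lemma~\ref{seq}. Write $\zeta_H=\zeta|_\fh$. If $\lambda_i\to\infty$, then $\zeta_H=0$. Along a subsequence, there is an $H$-invariant quaternionic subspace $W\subset V$ such that the triple $(H,W,\zeta_H)$, whose data carry a subscript $W$, has the following properties for each $R>1$ and all large $i$.
\begin{enumerate}
\item There is a homeomorphism $\Phi_i$ from $\{w\in Z_W : |w|<R\}/H$ onto an open subset of $\mu^{-1}(\lambda_i^2\zeta)/G$ containing the points at distance less than $R-1$ from $Gm_i$. It preserves stabilizers and is a diffeomorphism between the regular parts.
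\item Uniformly on the regular part, $\Phi_i^*g=(1+o(1))g_W$ and $\Phi_i^*\sigma_1=(1+o(1))\sigma_{1,W}$.
\item On compact subsets of the regular part, $\Phi_i^*g\to g_W$ smoothly. If $\lambda_i=1$, then also $\Phi_i^*A\to A_W$ uniformly on these subsets.
\end{enumerate}
If $x_i=\lambda_ip$ with $\lambda_i\to\infty$, one can take $H=G_p$ and $m_i=x_i$, and then $\Phi_i(0)=Gx_i$.
\end{proposition}

\begin{proof}
\emph{Step 1: the slice.} Put $\fq=\fh^\perp$, $U_i=\fq m_i$ and $v_i=x_i-m_i$. We may assume that $U_i\to U$ and $v_i\to v_\infty$. By \eqref{sep}, $|\eta m_i|\ge c_i|\eta|$ for $\eta\in\fq$. Hence $\fq(m_i+v)\to U$, smoothly for $v$ in a bounded set. Taking $v=v_i$ shows that $U,I_1U,I_2U,I_3U$ are mutually orthogonal. Let $W$ be the orthogonal complement of their sum.

For large $i$, the map $[\gamma,v]\mapsto\gamma(m_i+v)$ is a local diffeomorphism from $G\times_H\{v\perp U_i : |v|<5R\}$ onto the $5R$-neighborhood of $Gm_i$. It is also injective. Indeed, if $\gamma(m_i+v)=m_i+\tilde v$, then \eqref{sep} gives $\gamma=e^\eta h$ with $h\in H$ and $\eta\in\fq$ of size $o(1)$. So $\tilde v-hv=\eta m_i+o(|\eta m_i|)$, and projecting to $U_i$ gives $\eta=0$.

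For $v,\dot v\perp U_i$ with $|v|<5R$, and $\eta=\eta'+\eta''\in\fh\oplus\fq$, we have
\begin{equation}\label{split}
|\dot v+\eta(m_i+v)|^2=(1+o(1))\big(|\dot v+\eta'v|^2+|\eta''m_i|^2\big).
\end{equation}
Up to a factor $1+o(1)$, the quotient metric and the function $\sigma_1$ are thus those of the action of $H$ on the slice.

\emph{Step 2: the equations.} The point $m_i+v$ lies in the slice and satisfies the $\fq$-component of the moment map equation exactly when
\begin{equation}\label{qeq}
\langle\eta m_i,v\rangle=0,\qquad\langle I_a\eta m_i,v-v_i\rangle+\mu_a^\eta(v)-\mu_a^\eta(v_i)=0\qquad\forall\,\eta\in\fq.
\end{equation}
Let $\eta m_i$ run over a convergent orthonormal basis of $U_i$. Then $\eta\to0$, so \eqref{qeq} converges smoothly on bounded sets to the conditions $v\perp U$ and $v-v_\infty\perp I_aU$. For $h\in H$, the vector $hv_i$ solves the second equation, so $hv_\infty-v_\infty\perp I_aU$. Since $v_\infty\perp V^H$, averaging over $H$ gives $v_\infty\perp I_aU$. The limiting conditions therefore say that $v\in W$.

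By the implicit function theorem, the solutions of \eqref{qeq} in a fixed ball are the points $v=w+y(w)$, where $y=y_i$ is an $H$-equivariant map from a ball in $W$ to $W^\perp$, and $y_i\to0$ smoothly.

Let $\mu_H$ be the $\fh$-component of $\mu$. As $H$ fixes $m_i$, we have $\mu_H(m_i+v)=\mu_H(v)$. In particular $\lambda_i^2\zeta_H=\mu_H(v_i)$ is bounded, so $\zeta_H=0$ if $\lambda_i\to\infty$. In both cases the remaining equation is $F_1(w)=\zeta_H$, where
$$
F_s(w)=\mu_H(w)+s\,\mu_H(y(w)),\qquad s\in[0,1].
$$

\emph{Step 3: deforming $\{F_0=\zeta_H\}$ to $\{F_1=\zeta_H\}$.} We use Moser's method. Let $y'$ be the derivative of $y$ and put
$$
\Omega_a=I_a+s\,{}^ty'I_ay',\qquad\beta_a=\tfrac12\,{}^ty'I_ay.
$$
Equivariance gives $\eta y=y'\eta w$ for $\eta\in\fh$. Together with \eqref{mm}, this yields
\begin{equation}\label{F}
\nabla F_{s,a}^\eta=\Omega_a\eta w,\qquad\pa_sF_{s,a}^\eta=-\langle\beta_a,\eta w\rangle,\qquad\langle\Omega_a\eta w,\eta'w\rangle=(F_{s,a}-\zeta_{H,a})^{[\eta,\eta']}.
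\end{equation}
The operator $T$ on $W^3$ with entries $T_{ab}=-\Omega_a\Omega_b+\sum_c\epsilon_{abc}\Omega_c$ tends to the identity in $C^1$, and $\beta\to0$ in $C^1$. By Lemma~\ref{key}, for $|w|\le2R$ the system \eqref{sys} has a solution $\xi\in\fh^3$ with $|\xi|=o(1)$ uniformly. Consider the time-dependent vector field
$$
\dot w=\sum_b\Omega_b\xi_bw.
$$
It is equivariant, since $\xi w$ is unique. It is continuous, since $\xi$ is bounded and any limit of solutions is a solution. It has size $o(1)$. So by Peano's theorem, integral curves starting in $\{|w|\le R\}$ exist for $s\in[0,1]$. Along any of them, \eqref{sys} and \eqref{F} give
$$
\frac{d}{ds}F_{s,a}^\eta(w)=-\sum_{b,c}\epsilon_{abc}(F_{s,c}-\zeta_{H,c})^{[\xi_b,\eta]}.
$$
By Gronwall's inequality, the condition $F_s(w)=\zeta_H$ is preserved.

Let $w$ and $\tilde w$ be two integral curves satisfying this condition. Freeze $\xi$ at $w$ and put $f=\sum_aF_{s,a}^{\xi_a}$. Then $\dot w=\nabla f(w)$, $f(w)=f(\tilde w)$ and $|\Hess f|\le C|\xi|$. Taylor's formula gives $|\langle\dot w,\tilde w-w\rangle|\le C|\xi||w-\tilde w|^2$. The same holds with the curves exchanged, so
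$$
\Big|\frac{d}{ds}|w-\tilde w|^2\Big|=o(1)\,|w-\tilde w|^2.
$$
Hence these integral curves are unique, and the time-one map $\psi$ is equivariant and $(1+o(1))$-bi-Lipschitz for the Euclidean distance. Running the flow backwards shows that its image is open in $\{F_1=\zeta_H\}$ and contains the points with $|w|<R-\frac12$. Where the stabilizer is finite, the vector field is smooth, and it tends to zero smoothly on compact sets. There $\psi$ is a diffeomorphism converging smoothly to the identity.

Let $\Phi_i(w)$ be the orbit of $m_i+\psi(w)+y(\psi(w))$. Then (1) holds. Statement (2) follows from \eqref{split}, because an equivariant $(1+o(1))$-bi-Lipschitz map changes the quotient metric and each $|\eta w|$ by a factor $1+o(1)$. The first part of (3) follows from the smooth convergence of $\psi$, $y$ and $\fq(m_i+v)$.

For the second part, let $\xi_a$ solve \eqref{xi} at $x=m_i+v$. Both $\xi_a$ and $|\xi_ax|^2=2\zeta_a^{\xi_a}$ are bounded, so by \eqref{split} the $\fq$-component of $\xi_a$ tends to zero. For $\eta\in\fh$, equation \eqref{xi} reads $\langle\xi_av,\eta v\rangle=2\zeta_a^\eta$. So $\xi_a$ converges to the corresponding element for $(H,W,\zeta_H)$, and \eqref{A} gives $\Phi_i^*A\to A_W$.

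Finally, if $x_i=\lambda_ip$, then \eqref{sep} holds with $H=G_p$ and $m_i=x_i$. In this case $y(0)=0$ and $\psi(0)=0$.
\end{proof}

\section{Weitzenb\"ock formulas}\label{s4}

Let $D=d+d^*$ on $M$. For $t\in\bbR$, put $d_t=e^{-t\rho}de^{t\rho}$ and
$$
Q_t(u)=\|Du\|^2+t^2\big\||\nabla\rho|u\big\|^2,\qquad\cE_t(u)=\|d_tu\|^2+\|d_t^*u\|^2.
$$
In an orthonormal frame, define the bounded symmetric endomorphism $\cA=\sum_{i,j}A(e_i,e_j)[e^i\wedge,\iota_{e_j}]$ of the exterior algebra. By Lemma~\ref{hess}, Witten's formula \cite{Witten} for $u\in\Omega_c^j(M)$ takes the form
\begin{equation}\label{witten}
\cE_t(u)=Q_t(u)+2t(j-2k)\|u\|^2+t\langle\cA u,u\rangle.
\end{equation}

Types $(p,q)$ will refer to $I_1$. Since $\Delta=D^2$ preserves types, different types are orthogonal for $Q_t$. Define $\db_t$ and $\pa_t$ in the same way as $d_t$. In the next lemma, the term $A$ cancels exactly.

\begin{lemma}\label{bps}
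For $u\in\Omega_c^{p,q}(M)$ and $t\in\bbR$,
\begin{equation}\label{bps1}
Q_t(u)+4t(q-k)\|u\|^2\ge\|\db_tu\|^2,\qquad Q_t(u)+4t(p-k)\|u\|^2\ge\|\pa_tu\|^2.
\end{equation}
Consequently,
\begin{equation}\label{bps2}
Q_t(u)\ge2|t|\big(|p+q-2k|+|p-q|\big)\|u\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z_1,\dots,Z_{2k}$ be a unitary frame of $T^{1,0}M$. Let $\bar\iota_j$ be contraction with $\bar Z_j$ and $\bar\varepsilon_j$ its adjoint. Then $\db=\sum\bar\varepsilon_j\nabla_{\bar Z_j}$ and $\db^*=-\sum\bar\iota_j\nabla_{Z_j}$. Expanding the anticommutator $\Box_t=\{\db_t,\db_t^*\}$ gives
$$
\Box_t=\tfrac12\big(\Delta+t^2|\nabla\rho|^2\big)+\sqrt{-1}\,t\nabla_{I_1\nabla\rho}+t\,\cD(\Hess\rho),\qquad
\cD(\Theta)=\sum_{j,l}\Theta(Z_l,\bar Z_j)[\bar\varepsilon_j,\bar\iota_l].
$$
The operator $\overline{\Box}_t=\{\pa_t,\pa_t^*\}$ is given by the complex conjugate formula.

The complex structure $I_2$ acts on forms as a parallel isometry $J$. It commutes with $\Delta$, since $(M,I_2)$ is K\"ahler. It also exchanges $T^{1,0}M$ and $T^{0,1}M$, so $J^{-1}\overline{\cD}(\Theta)J=\cD(I_2^*\Theta)$. The first order terms therefore cancel in the sum
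$$
\Box_t+J^{-1}\overline{\Box}_tJ=\Delta+t^2|\nabla\rho|^2+t\,\cD(\Hess\rho+I_2^*\Hess\rho).
$$
Now $\cD(\Theta)=\cD(I_1^*\Theta)$, so by \eqref{avg} the last term is $2t\,\cD(g)=4t(q-k)$. Pairing with $u$ gives the first inequality in \eqref{bps1}, and the second is its conjugate. Since $Q_t=Q_{-t}$, we obtain $Q_t(u)\ge4|t|\max(|p-k|,|q-k|)\|u\|^2$, which is \eqref{bps2}.
\end{proof}

\section{$L^2$-cohomology near the singularities}\label{s5}

To use Lemma~\ref{bps}, we must know that compactly supported forms are dense in the relevant domains. Let $D_{\min}$ be the closure of $D$ on $\Omega_c^*(M)$, and $D_{\max}$ its adjoint. Derivatives are taken in the sense of distributions on $M$. Cutting off with functions of $\sigma_1/\epsilon$ and $\epsilon|x|$, and then mollifying, shows that
\begin{equation}\label{cut}
u,\ Du,\ u/\sigma_1\in L^2\quad\Longrightarrow\quad u\in\Dom D_{\min}.
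\end{equation}
We also use the standard self-adjoint extension $\widetilde D=d_{\max}+(d_{\max})^*$ of $D$, see \cite{BL}. Forms in its domain satisfy $du,d^*u\in L^2$.

\begin{definition}
A triple is \textbf{tame} if $D_{\min}=D_{\max}$ and $\|u/\sigma_1\|\le C(\|Du\|+\|u\|)$ on this domain.
\end{definition}

The next lemma lets us transfer this estimate with only $C^0$ control of the metric.

\begin{lemma}\label{pert}
For a tame triple, there are $\delta,C>0$ with the following property. Let $\mathcal U\subset X$ be open, and let $g'$ be a smooth metric on $\mathcal U\cap M$ with $|g'-g|_g\le\delta$. If $u$ is supported in a compact subset of $\mathcal U$ and $u,du,d^*_{g'}u\in L^2$, then
\begin{equation}\label{hardy}
\|u/\sigma_1\|\le C\big(\|du\|+\|d^*_{g'}u\|+\|u\|\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the closure of $d\Omega_c^*(M)$ for the metric $g$. For $f\in L^2$, the form $\Pi f$ is closed and $(1-\Pi)f$ is coclosed. By tameness,
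\begin{equation}\label{proj}
\|(1-\Pi)f/\sigma_1\|\le C(\|df\|+\|f\|),\qquad\|\Pi f/\sigma_1\|\le C(\|d^*f\|+\|f\|)
\end{equation}
whenever the right-hand sides are finite. For $h\in L^2$, write
$$
\Pi(\sigma_1h)=\sigma_1\Pi h-(1-\Pi)(\sigma_1\Pi h)+\Pi\big(\sigma_1(1-\Pi)h\big).
$$
As $\sigma_1$ is Lipschitz, $d(\sigma_1\Pi h)$ and $d^*(\sigma_1(1-\Pi)h)$ have norm at most $C\|h\|$. So \eqref{proj} shows that $\Pi$ is bounded on $\sigma_1L^2$.

Write the $L^2$ product of $g'$ as $\langle B\,\cdot,\cdot\rangle$, where $B$ is a bundle map, extended by the identity outside $\mathcal U$. Then $|B-1|\le C\delta$ and $d^*Bu=Bd^*_{g'}u$. By \eqref{proj}, the form
$$
\big(1+\Pi(B-1)\big)u=(1-\Pi)u+\Pi Bu
$$
lies in $\sigma_1L^2$, with norm bounded by the right-hand side of \eqref{hardy}. For small $\delta$, the same Neumann series inverts $1+\Pi(B-1)$ on $L^2$ and on $\sigma_1L^2$. This proves \eqref{hardy}.
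\end{proof}

\begin{proposition}\label{cone}
Every triple $(G,V,0)$ is tame. If $V^G=0$, the link $L=M\cap\{|x|=1\}$ has finite dimensional $L^2$-cohomology.
\end{proposition}

\begin{proof}
We use induction on $G$. If $G$ is finite, then $M=V/G$ and the result is clear. Otherwise, $M$ is the Riemannian product of $V^G$ with the regular part for $(V^G)^\perp$. On a product, $D$ is the graded sum of the operators of the factors. It is essentially self-adjoint if they are, and $\|Du\|^2$ is the sum of the two contributions. So we may assume that $V^G=0$. Then $M=(0,\infty)_r\times L$, with $\rho=r^2/2$ and $A=0$.

\emph{Step 1: away from the vertex.} Every $p\ne0$ has a proper stabilizer. Proposition~\ref{model} with $x_i=\lambda_ip$, the induction hypothesis and Lemma~\ref{pert} give \eqref{hardy} for the metric of $M$ near $p$. By a partition of unity, \eqref{hardy} holds for forms supported in a given annulus. By \eqref{cut}, for $\chi\in C_c^\infty(0,\infty)$ we get $\chi(r)\Dom\widetilde D\subset\Dom D_{\min}$. Taking adjoints gives $\chi(r)\Dom D_{\max}\subset\Dom\widetilde D$. Hence any $u\in\Dom D_{\max}$ supported in an annulus lies in $\Dom D_{\min}$ and satisfies \eqref{hardy}.

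Trivialize the exterior algebra by radial parallel transport. With $c(dr)=dr\wedge-\,\iota_{\pa_r}$, we have as usual \cite{Cheeger}
$$
D=c(dr)\Big(\pa_r+\frac{4k-1}{2r}+\frac Sr\Big).
$$
Here $S$ is a symmetric elliptic operator of order one on $L$, which preserves parity and anticommutes with $c(dr)$. Applying the previous paragraph to $\chi(r)\psi$, we find
\begin{equation}\label{link}
\|\psi/\sigma\|\le C(\|S\psi\|+\|\psi\|)\qquad\text{whenever }\psi,S\psi\in L^2(L).
\end{equation}
Cutting off in $\sigma$ shows that $S$ is essentially self-adjoint. By Rellich's theorem on the compact sets $L\cap\{\sigma\ge\epsilon\}$, it has compact resolvent. In the same way, the forms $\psi$ on $L$ with $\psi,d\psi,d^*\psi\in L^2$ embed compactly in $L^2$. So $L$ has finite dimensional $L^2$-cohomology.

Expand $u=r^{-(4k-1)/2}\sum f_s(r)\psi_s$ in an orthonormal basis of eigenforms of $S$, where $s$ denotes the eigenvalue. For $u$ supported in an annulus,
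\begin{equation}\label{modes}
\|Du\|^2=\sum\int_0^\infty\Big|f_s'+\frac srf_s\Big|^2dr=\sum\int_0^\infty\Big(|f_s'|^2+\frac{s(s+1)}{r^2}|f_s|^2\Big)dr.
\end{equation}
On the mode $\psi_s$, the form $Q_1$ is thus a radial harmonic oscillator, and the infimum of $Q_1(u)/\|u\|^2$ is $2+2|s+\frac12|$. In particular $Q_1\ge2$ on all forms. By \eqref{bps2}, $Q_1\ge4$ on all types other than $(k,k)$.

\emph{Step 2: $S$ has no eigenvalue in $[-\frac12,\frac12]$.} The map $c(dr)$ sends the eigenvalue $s$ to $-s$ and reverses parity. If there were an eigenvalue in $(-\frac12,\frac12)$, there would be one with an odd eigenform. On that mode the infimum of $Q_1$ is less than $4$, a contradiction.

It remains to exclude $s=-\frac12$. Let $\psi$ be an eigenform, so that $u_0=r^{1-2k}\psi$ satisfies $Du_0=0$. Put $u=e^{-r^2/2}u_0$. A logarithmic cutoff at $r=0$ shows that $u$ lies in the completion $\mathcal F$ of $\Omega_c^*(M)$ for $Q_1$, and direct computation gives $Q_1(u)=2\|u\|^2$. By the two lower bounds for $Q_1$, the form $u_0$ is of type $(k,k)$. Having pure degree, it is closed and coclosed.

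Let $Y=r\pa_r$ and $v=e^{-r^2/2}\iota_Yu_0$. The Lie derivative of $u_0$ along $Y$ is $u_0$, so $d\iota_Yu_0=u_0$. Using $d_1^*=d^*+\iota_Y$, we obtain
$$
d_1v=u,\qquad d_1^*u=2v,\qquad d_1^*v=0.
$$
By \eqref{link}, $v/\sigma\in L^2$, so $v\in\mathcal F$. Hence $\cE_1(v)=\|u\|^2=\langle v,d_1^*u\rangle=2\|v\|^2$. As $v$ has degree $2k-1$, \eqref{witten} gives $Q_1(v)=4\|v\|^2$. Write $v=v'+v''$ with $v'$ of type $(k,k-1)$ and $v''$ of type $(k-1,k)$. By \eqref{bps1},
$$
0=Q_1(v)-4\|v\|^2\ge\|\db_1v'\|^2+\|\pa_1v''\|^2.
$$
Taking the $(k,k)$-part of $u=d_1v$ gives $u=\db_1v'+\pa_1v''=0$, a contradiction.

\emph{Step 3: conclusion.} Let $u\in\Dom D_{\max}$. Its projections to the spectral subspaces $|s|\le N$ converge to $u$ in the graph norm. For each mode, $f_s$ and $f_s'+sf_s/r$ are in $L^2$. Since $|s|>\frac12$, the one-dimensional Hardy inequality gives $f_s/r\in L^2$. Each mode is therefore a limit of forms supported in annuli, and $D_{\max}=D_{\min}$. Finally, \eqref{modes} and Hardy's inequality give $\|Du\|^2\ge\sum(s+\frac12)^2\|f_s/r\|^2$. Since $(s+\frac12)^2\ge c(1+s^2)$ on the spectrum, \eqref{link} yields $\|u/\sigma\|\le C\|Du\|$.
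\end{proof}

\begin{theorem}\label{tame}
Every triple is tame.
\end{theorem}

\begin{proof}
We claim that there are $\lambda,C\ge1$ such that, at the level $\lambda^2\zeta$,
\begin{equation}\label{unif}
\|u/\sigma_1\|\le C(\|du\|+\|d^*u\|+\|u\|)
\end{equation}
for all $u$ with $u,du,d^*u\in L^2$ that are supported in a ball of radius $1$ centered on the level set. If not, \eqref{unif} fails with $\lambda=C=i$ on a ball centered at some $x_i$. Apply Proposition~\ref{model} with $\lambda_i=i$. The model has $\zeta_H=0$, so it is tame by Proposition~\ref{cone}. Lemma~\ref{pert} then gives \eqref{unif} on these balls with a constant independent of $i$, a contradiction.

The partition \eqref{ims} with $\tau=\frac12$ removes the condition on the support, and rescaling gives \eqref{unif} at the level $\zeta$. By \eqref{cut}, $\widetilde D\subset D_{\min}$. Thus $D_{\min}$ is self-adjoint. On its domain $\|du\|^2+\|d^*u\|^2=\|Du\|^2$, so \eqref{unif} is the required estimate.
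\end{proof}

From now on we write $D$ for the self-adjoint closure, so that $\cH^*(M)=\ker D$. By Theorem~\ref{tame} and Rellich's theorem, $\Dom D$ embeds compactly in $L^2$ of any bounded subset of $M$.

Let $\cL^*$ be the complex of sheaves on $X$ whose sections are the forms $u$ on $M$ such that $u$ and $du$ are $L^2$ near every point of $X$. Invariant functions on $V$ provide partitions of unity, so these sheaves are fine.

\begin{proposition}\label{IC}
The complex $\cL^*$ is quasi-isomorphic to the intersection complex of $X$.
\end{proposition}

\begin{proof}
On the orbifold $M$, both complexes resolve the constant sheaf. Let $p\in X\setminus M$ lie on a stratum of codimension $2c$. By Proposition~\ref{model} with $x_i=\lambda_ip$, it has a basis of neighborhoods whose regular parts are quasi-isometric to the product of a Euclidean ball with a truncated cone over a link $L$ of dimension $2c-1$. The stratum corresponds to the ball times the vertex. By Proposition~\ref{cone}, $H^*_{(2)}(L)$ is finite dimensional.

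Cheeger's Poincar\'e lemma and cone formula \cite{Cheeger}, see also \cite[\S3]{CGM}, apply under this hypothesis. They state that the $L^2$-cohomology of such a neighborhood is $H^j_{(2)}(L)$ for $j<c$ and vanishes for $j\ge c$. Once the stratum is removed, the cohomology of $\cL^*$ is $H^j_{(2)}(L)$ in all degrees, and restriction is an isomorphism for $j<c$. These are the axioms characterizing the intersection complex \cite[\S3]{GM}.
\end{proof}

In particular, a form in $\cH^*(M)$ has a class in $IH^*(X)$. Orthogonal projection to $\cH^*(M)$ defines a map $IH_c^*(X)\to\cH^*(M)$, because $\cH^*(M)\subset\Dom D_{\min}$ is orthogonal to the range of $d_{\max}$.

\section{A spectral gap in odd degrees}\label{s6}

For $t\neq0$, let $d_t$ act on $L^2$ with its maximal domain and let $d_t^*$ be its adjoint. Cutting off in $|x|$ and using Theorem~\ref{tame}, we see that $\Omega_c^*(M)$ is dense in $\Dom d_t\cap\Dom d_t^*$. By \eqref{witten}, this space is the completion of $\Omega_c^*(M)$ for $Q_t+\|\cdot\|^2$, and the formulas of \S\ref{s4} hold on it. It embeds compactly in $L^2$, since $|\nabla\rho|^2\ge2\rho-C$. So $d_t$ has closed range, and its cohomology is isomorphic to the finite dimensional space $\cK_t^*=\ker d_t\cap\ker d_t^*$.

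We begin with a version of Hitchin's theorem \cite{Hitchin} that requires neither completeness nor an exact K\"ahler form.

\begin{lemma}\label{hit}
Every $u\in\cH^*(M)$ is of type $(k,k)$ and satisfies $\langle\cA u,u\rangle=0$.
\end{lemma}

\begin{proof}
Let $u_t=e^{-t\rho}u$ for $t>0$. By dominated convergence, as $t\to0$,
\begin{equation}\label{small}
Q_t(u_t)=2t^2\big\||\nabla\rho|u_t\big\|^2\le4t\int_Mt\rho\,e^{-2t\rho}|u|^2=o(t).
\end{equation}
By \eqref{bps2}, the components of $u$ of type other than $(k,k)$ vanish. Since $\cE_{\pm t}(u_t)\ge0$, formula \eqref{witten} then gives $t|\langle\cA u_t,u_t\rangle|\le Q_t(u_t)=o(t)$.
\end{proof}

The following extends the second assertion from the kernel of $D$ to all forms of low energy.

\begin{proposition}\label{negl}
For every $\delta>0$ there is a constant $C_\delta$ such that
\begin{equation}\label{star}
|\langle\cA u,u\rangle|\le\delta\|u\|^2+C_\delta\|Du\|^2\qquad\forall\,u\in\Dom D.
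\end{equation}
\end{proposition}

\begin{proof}
We use induction on $G$. The tensor $A$ comes from the second factor of $V=V^G\oplus(V^G)^\perp$. As in Proposition~\ref{cone}, we may therefore assume that $V^G=0$.

\emph{Step 1: forms supported near infinity.} Fix $\delta$. If $|x_i|\to\infty$ in Proposition~\ref{model}, with $\lambda_i=1$, then $H$ is a proper subgroup and is the stabilizer of a point of $V$. Also $W$ is a subrepresentation of $V$. Up to isomorphism there are finitely many such triples $(H,W,\zeta_H)$. By induction, \eqref{star} holds for all of them with one constant $C_\delta$.

Given $\tau>0$, we claim that there is $R$ such that
\begin{equation}\label{ball}
|\langle\cA u,u\rangle|\le2\delta\|u\|^2+C_\delta\|Du\|^2
\end{equation}
for all $u\in\Dom D$ supported in a ball of radius $2\tau$ centered at a point $x\in Z$ with $|x|\ge R$. Otherwise, there are $x_i\to\infty$ and forms $u_i$ of norm one violating \eqref{ball}. As $\cA$ is bounded, so is $\|Du_i\|$. By Theorem~\ref{tame}, so is $\|u_i/\sigma_1\|$.

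Pull back $u_i$ by the maps $\Phi_i$ of Proposition~\ref{model}. By (3) and elliptic estimates, the resulting forms are bounded in $H^1$ on compact subsets of $M_W$. They are supported in a fixed bounded set, and by (2) their mass in $\{\sigma_{1,W}<\epsilon\}$ is $O(\epsilon^2)$. A subsequence therefore converges in $L^2$ to a form $u$ on $M_W$ with $\|u\|=1$ and $\|Du\|\le\liminf\|Du_i\|$. By (3) and the boundedness of $\cA$, we have $\langle\cA u_i,u_i\rangle\to\langle\cA_Wu,u\rangle$. Hence $|\langle\cA_Wu,u\rangle|\ge2\delta+C_\delta\|Du\|^2$. Since $u\in\Dom D$ by Theorem~\ref{tame}, this contradicts \eqref{star} for the model and proves the claim.

Now let $u$ be supported in $\{|x|>R\}$. Applying \eqref{ball} to $\chi_zu$ and integrating in $z$, we get from \eqref{ims} that
$$
|\langle\cA u,u\rangle|\le(2\delta+CC_\delta\tau^{-2})\|u\|^2+2C_\delta\|Du\|^2.
$$
The constant $C_\delta$ does not depend on $\tau$, so we can take $\tau$ large. Thus for each $\delta$, an estimate of the form \eqref{star} holds outside a bounded set.

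\emph{Step 2: all forms.} If \eqref{star} fails for some $\delta$, there are $u_i$ with $\|u_i\|=1$, $Du_i\to0$ and $|\langle\cA u_i,u_i\rangle|>\delta$. We may assume that $u_i$ converges weakly to some $u\in\cH^*(M)$. Then $v_i=u_i-u$ tends to zero in $L^2$ on bounded sets, and $Dv_i\to0$. If $\chi$ is a cutoff equal to $1$ outside a bounded set, it follows that $(1-\chi)v_i\to0$ and $D(\chi v_i)\to0$. Applying Step 1 to $\chi v_i$, with arbitrarily small $\delta$, gives $\langle\cA v_i,v_i\rangle\to0$. Therefore $\langle\cA u_i,u_i\rangle\to\langle\cA u,u\rangle$. This limit is zero by Lemma~\ref{hit}, a contradiction.
\end{proof}

\begin{corollary}\label{gap}
For all sufficiently small $t>0$, we have $\cE_t(u)\ge t\|u\|^2$ on forms of degree $j$, provided that $j$ is odd or $j>2k$.
\end{corollary}

\begin{proof}
By \eqref{witten} and \eqref{star} with $\delta=\frac12$,
$$
\cE_t(u)\ge(1-tC_{1/2})Q_t(u)+\Big(2t(j-2k)-\frac t2\Big)\|u\|^2.
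$$
If $j$ is odd, then $p\ne q$ for every type, so $Q_t(u)\ge2t(|j-2k|+1)\|u\|^2$ by \eqref{bps2}. If $j>2k$, we simply use $Q_t\ge0$. In both cases $\cE_t(u)\ge(\frac32t-O(t^2))\|u\|^2$.
\end{proof}

\section{Reduced $L^2$-cohomology of quiver varieties}\label{s7}

We first identify the cohomology of the deformed complex.

\begin{lemma}\label{end}
For $t>0$, multiplication by $e^{t\rho}$ induces an isomorphism from the cohomology of $d_t$ to $IH^*(X)$. If $c$ is a closed form with $e^{t\rho}c\in L^2$, then its class in $IH^*(X)$ comes from $IH^*_c(X)$.
\end{lemma}

\begin{proof}
Take $R\geq1$ so large that $|\nabla\rho|^2\ge\rho$ on $\{\rho\ge R\}$. By Lemma~\ref{hess}, the vector field $\pa_\rho=\nabla\rho/|\nabla\rho|^2$ has covariant derivative $O(1/\rho)$ there, both on $M$ and on $Z\cap\{\sigma>0\}$. Its flow from the level $\rho'$ to the level $\rho>\rho'$ thus distorts lengths by at most $(\rho/\rho')^C$. This applies in particular to the orbit directions $\eta x$, so the flow never reaches $\{\sigma=0\}$. It therefore identifies the end $M\cap\{\rho\ge R\}$ with a product $[R,\infty)\times\Sigma$.

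On the end, consider the usual homotopy operator $u\mapsto\int_{\rho_0}^\rho\iota_{\pa_\rho}u\,d\rho'$, averaged over $\rho_0\in(R,R+1)$. It preserves the forms that are $L^2$ on bounded sets. It is also bounded on $e^{t\rho}L^2$, by Schur's test for the kernel $e^{-t(\rho-\rho')}(\rho/\rho')^C$ on $\rho>\rho'$. So on the end, the complex of forms with $u,du\in e^{t\rho}L^2$ and the complex of forms with $u,du$ in $L^2$ on bounded sets both retract to the $L^2$ complex of $\Sigma$. Their quotient is therefore acyclic. By a cutoff, it coincides with the quotient of the two corresponding complexes on all of $M$. The first assertion now follows from Proposition~\ref{IC}.

For the second, the integral $b=-\int_\rho^\infty\iota_{\pa_\rho}c\,d\rho'$ converges, is $L^2$ on bounded subsets of the end and satisfies $db=c$ there. If $\chi$ is supported in the end and equals $1$ near infinity, then $c-d(\chi b)$ has compact support in $X$.
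\end{proof}

\begin{theorem}\label{reg}
For every triple, $\cH^j(M)=0$ if $j\ne2k$, and $IH^j(X)=0$ if $j$ is odd or $j>2k$. The maps $IH_c^{2k}(X)\to\cH^{2k}(M)\to IH^{2k}(X)$ are isomorphisms.
\end{theorem}

\begin{proof}
The vanishing statements follow from Lemma~\ref{hit}, Corollary~\ref{gap} and Lemma~\ref{end}.

Let $t>0$ be small, and let $f\in\Dom d_t^*$ be $d_t$-exact of degree $2k$. Write $f=d_tb$ with $b\perp\ker d_t$. Then $d_t^*b=0$, so Corollary~\ref{gap} in degree $2k-1$ gives $\|f\|^2\ge t\|b\|^2$. Since $\|f\|^2=\langle d_t^*f,b\rangle$, we conclude that
\begin{equation}\label{exact}
\|f\|^2\le t^{-1}\|d_t^*f\|^2.
\end{equation}

\emph{Injectivity of $\cH^{2k}(M)\to IH^{2k}(X)$.} Suppose that $u\in\cH^{2k}(M)$ has trivial class. By Lemma~\ref{end}, $u_t=e^{-t\rho}u$ is $d_t$-exact for every $t>0$. Moreover $d_t^*u_t=2t\iota_{\nabla\rho}u_t$. So \eqref{exact} and \eqref{small} give
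$$
\|u_t\|^2\le4t\big\||\nabla\rho|u_t\big\|^2\longrightarrow0\qquad(t\to0).
$$
Hence $u=0$.

\emph{Surjectivity.} Let $h\in\cK_{-t}^{2k}$ have norm one. Then $c=e^{-t\rho}h$ is closed, and we claim that its class in $IH^{2k}(X)$ is non-zero when $t$ is small. Take $\delta=1/100$ in \eqref{star} and assume $tC_\delta\le\frac12$. Since $\cE_{-t}(h)=0$, formula \eqref{witten} gives $Q_t(h)\le2\delta t$. Thus
$$
t\big\||\nabla\rho|h\big\|^2\le2\delta,\qquad\int_Mt\rho|h|^2\le\delta+Ct.
$$
If the class of $c$ vanished, $f=e^{-2t\rho}h$ would be $d_t$-exact. From $d^*h=t\iota_{\nabla\rho}h$ we get $d_t^*f=4t\iota_{\nabla\rho}f$. So \eqref{exact} would give
$$
1-4\delta-4Ct\le\int_M(1-4t\rho)|h|^2\le\|f\|^2\le16t\big\||\nabla\rho|h\big\|^2\le32\delta.
$$
This is false for small $t$, which proves the claim.

The Hodge star identifies $\cK_{-t}^{2k}$ with $\cK_t^{2k}\cong IH^{2k}(X)$. By dimension, every class in $IH^{2k}(X)$ is therefore represented by a closed form $c$ with $e^{t\rho}c\in L^2$. By Lemma~\ref{end}, the map $IH_c^{2k}(X)\to IH^{2k}(X)$ is onto. It is an isomorphism, because the two spaces have the same finite dimension by Poincar\'e duality \cite{GM}.

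Finally, a closed $L^2$ form differs from its harmonic projection by an $L^2$ limit of elements of $d\Omega_c^*(M)$. As $d_t$ has closed range, the two have the same class in $IH^*(X)$. So the isomorphism $IH_c^{2k}(X)\to IH^{2k}(X)$ factors as in the statement. The second map is injective, hence both are isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and \ref{local}]
Let $K$ be the stabilizer of a point of $\cS$, and let $N$ be its normalizer in $G$. On $V^K$, the map $\mu$ takes values in the $K$-invariant covectors that vanish on $\fk$, and it is the moment map of $N/K$. We thus obtain a triple $(N/K,V^K,\zeta)$, and $\cS$ is isometric to a connected component of the part of its quotient where the action is free \cite{DS}.

Let $M'$ be the component of the regular part of this triple that contains $\cS$, and let $X'$ be its closure. All the objects above split as direct sums over the components of the regular part. So Theorem~\ref{tame}, Proposition~\ref{IC} and Theorem~\ref{reg} hold for $M'$ and $X'$.

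The complement $M'\setminus\cS$ is the orbifold locus, which has real codimension at least $4$. By cutting off near it, $\Omega_c^*(\cS)$ is dense in $\Omega_c^*(M')$ for the $H^1$ norm. Hence $D$ is essentially self-adjoint on $\cS$, we have $\cH^*(\cS)=\cH^*(M')$, and the complexes of $L^2$ forms on $\cS$ and $M'$ coincide.

The natural map $X'\to\overline{\cS}$ is holomorphic for $I_1$, proper, and bijective over $\cS$. Its fibers are finite, since a $G$-orbit meets $V^K$ in finitely many $N$-orbits \cite[II.5.7]{Bredon}. It is thus a finite bimeromorphic map, and so it sends the intersection complex of $X'$ to that of $\overline{\cS}$ \cite[\S6.2]{GM}. Both theorems follow.
\end{proof}

Corollary~\ref{maincor} follows by summing over the open strata. Outside middle degree the image of $IH^*_c$ in $IH^*$ is zero, by the vanishing above middle degree and Poincar\'e duality.

We end by comparing the two genericity conditions of \cite{DR}. Consider a quiver with dimension vector $\mathbf v$, adjacency matrix $\mathsf A$, in which loops are counted twice, and Cartan matrix $\mathsf C=2\operatorname{Id}-\mathsf A$. The parameter $\zeta$ is \textbf{generic} if $\zeta\cdot\theta\ne0$ in $\bbR^3$ for every non-zero integer vector $\theta$ with $0\le\theta\le\mathbf v$ and ${}^t\theta\mathsf C\theta\le2$. It is \textbf{properly generic} if, in addition, the induced parameter is generic for the quiver describing the slice at each non-zero $m\in\mu^{-1}(0)$ with non-trivial stabilizer.

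\begin{proposition}\label{pg}
Every generic parameter is properly generic. Hence the theorem of \cite{DR} stating that the Nakajima metric is QAC applies to all generic $\zeta$.
\end{proposition}

\begin{proof}
By \cite[Lemma~6.5]{N94}, the stabilizer of $m$ is $\prod_i\mathrm U(\hat v_i)$. Here $\hat v_i$ is the multiplicity in $m$ of a simple unframed summand with dimension vector $\mathbf v^{(i)}$, so that $\sum_i\hat v_i\mathbf v^{(i)}\le\mathbf v$. The induced parameter has components $\hat\zeta_i=\zeta\cdot\mathbf v^{(i)}$.

The edge maps from the $i$-th to the $j$-th summand form a space of complex dimension ${}^t\mathbf v^{(i)}\mathsf A\mathbf v^{(j)}$. By Schur's lemma, the quaternionic span of the orbit directions occupies $2({}^t\mathbf v^{(i)}\mathbf v^{(j)}-\delta_{ij})$ of these dimensions. The difference is the $(i,j)$ entry of the adjacency matrix of the slice quiver. Its Cartan matrix is therefore $\hat{\mathsf C}_{ij}={}^t\mathbf v^{(i)}\mathsf C\mathbf v^{(j)}$.

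Let $\hat\theta\ne0$ be an integer vector with $0\le\hat\theta\le\hat v$ and ${}^t\hat\theta\hat{\mathsf C}\hat\theta\le2$. Then $\theta=\sum_i\hat\theta_i\mathbf v^{(i)}$ is non-zero, $0\le\theta\le\mathbf v$ and ${}^t\theta\mathsf C\theta\le2$. Hence $\hat\zeta\cdot\hat\theta=\zeta\cdot\theta\ne0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} Z.~M. Ahmed and D.~W. Stroock, \emph{A Hodge theory for some non-compact manifolds}, J. Differential Geom. \textbf{54} (2000), 177--225.

\bibitem{Bredon} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{BL} J.~Br\"uning and M.~Lesch, \emph{Hilbert complexes}, J. Funct. Anal. \textbf{108} (1992), 88--132.

\bibitem{Bueler} E.~L. Bueler, \emph{The heat kernel weighted Hodge Laplacian on noncompact manifolds}, Trans. Amer. Math. Soc. \textbf{351} (1999), 683--713.

\bibitem{Carron} G.~Carron, \emph{Cohomologie $L^2$ des vari\'et\'es QALE}, J. Reine Angew. Math. \textbf{655} (2011), 1--59.

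\bibitem{Cheeger} J.~Cheeger, \emph{On the Hodge theory of Riemannian pseudomanifolds}, Proc. Sympos. Pure Math. \textbf{36} (1980), 91--146.

\bibitem{CGM} J.~Cheeger, M.~Goresky and R.~MacPherson, \emph{$L^2$-cohomology and intersection homology of singular algebraic varieties}, Ann. of Math. Stud. \textbf{102} (1982), 303--340.

\bibitem{DS} A.~Dancer and A.~Swann, \emph{The geometry of singular quaternionic K\"ahler quotients}, Internat. J. Math. \textbf{8} (1997), 595--610.

\bibitem{DR} P.~Dimakis and F.~Rochon, \emph{Asymptotic geometry at infinity of quiver varieties}, arXiv:2410.15424.

\bibitem{DoS} N.~Dorey and A.~Singleton, \emph{An index for superconformal quantum mechanics}, arXiv:1812.11816.

\bibitem{GS} K.~Galicki and S.~Salamon, \emph{Betti numbers of $3$-Sasakian manifolds}, Geom. Dedicata \textbf{63} (1996), 45--68.

\bibitem{GM} M.~Goresky and R.~MacPherson, \emph{Intersection homology II}, Invent. Math. \textbf{72} (1983), 77--129.

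\bibitem{Hausel} T.~Hausel, \emph{S-duality in hyperk\"ahler Hodge theory}, arXiv:0709.0504.

\bibitem{HHM} T.~Hausel, E.~Hunsicker and R.~Mazzeo, \emph{Hodge cohomology of gravitational instantons}, Duke Math. J. \textbf{122} (2004), 485--548.

\bibitem{Hitchin} N.~Hitchin, \emph{$L^2$-cohomology of hyperk\"ahler quotients}, Comm. Math. Phys. \textbf{211} (2000), 153--165.

\bibitem{KR} C.~Kottke and F.~Rochon, \emph{$L^2$-cohomology of quasi-fibered boundary metrics}, Invent. Math. \textbf{236} (2024), 1083--1131.

\bibitem{Mayrand} M.~Mayrand, \emph{Stratification of singular hyperk\"ahler quotients}, Complex Manifolds \textbf{9} (2022), 261--284.

\bibitem{N94} H.~Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac-Moody algebras}, Duke Math. J. \textbf{76} (1994), 365--416.

\bibitem{Rochon} F.~Rochon, \emph{G\'eom\'etrie \`a l'infini des vari\'et\'es hyperk\"ahl\'eriennes toriques}, arXiv:2507.09451.

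\bibitem{SS} G.~Segal and A.~Selby, \emph{The cohomology of the space of magnetic monopoles}, Comm. Math. Phys. \textbf{177} (1996), 775--787.

\bibitem{Sen} A.~Sen, \emph{Dyon-monopole bound states, self-dual harmonic forms on the multi-monopole moduli space, and $SL(2,\mathbb Z)$ invariance in string theory}, Phys. Lett. B \textbf{329} (1994), 217--221.

\bibitem{VW} C.~Vafa and E.~Witten, \emph{A strong coupling test of S-duality}, Nuclear Phys. B \textbf{431} (1994), 3--77.

\bibitem{Witten} E.~Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. \textbf{17} (1982), 661--692.

\end{thebibliography}

\end{document}
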